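# Random Julia sets without an expansion hypothesis: dimension rigidity, noise-induced hyperbolicity and Bowen's formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two theorems on compositions of rational maps drawn from a compact family. The first extends Zdunik's rigidity theorem to every stationary ergodic sequence: the Julia set has strictly larger dimension than its equilibrium measure, unless the maps are coverings between Euclidean orbifolds. A version holds for each individual sequence. The second concerns independent maps with complex noise of any size. Either the Julia set is the whole sphere, or the system is almost surely hyperbolic. In the latter case Bowen's formula holds, the dimension is less than two and locally Lipschitz in the law, the Hausdorff measure vanishes, and the packing measure is infinite. This applies to $z^2+c_n$ with $c_n$ uniformly distributed in any disc.

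## 1. Introduction

Let $\mathcal K$ be a compact set of rational maps of degree at least 2, and let $\theta$ be the shift on $\mathcal K^{\mathbb Z}$. For $\omega=(f_n)\in\mathcal K^{\mathbb Z}$ put
$$f_{m,n}=f_{n-1}\circ\dots\circ f_m,\qquad d_n=\deg f_n,\qquad d_{m,n}=\deg f_{m,n}.$$
One-sided sequences are extended to the past arbitrarily. The Julia set $J_m$ is the set where $(f_{m,n})_{n>m}$ is not normal. It is the support of the equilibrium measure $\mu_m=\lim_n d_{m,n}^{-1}f_{m,n}^*\sigma$, where $\sigma$ is normalized spherical area. For polynomials, $J_m$ is the boundary of the basin of infinity and $\mu_m$ is its harmonic measure [FS, Jo]. We write $J=J_0$ and $\mu=\mu_0$, and $Df$ denotes the norm of the derivative in the spherical metric.

### Previous results

For a single map, Zdunik [Zd] proved that $\dim_HJ>\dim_H\mu$ except for power, Chebyshev and Lattès maps. Hence a connected polynomial Julia set is a circle, a segment, or has dimension greater than one. See [X1, X2] for recent work on related rigidity questions.

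Mayer, Skorulski and Urbański [MSU] developed the dimension theory of *expanding* random maps (see also [Ru]). They proved:

1. Bowen's formula for the dimension $h$;
2. $\mathcal H^h(J)=0$ and $\mathcal P^h(J)=\infty$ for uniformly expanding i.i.d. systems, *provided* the asymptotic variance of the pressure is positive;
3. $1<h<2$ for small i.i.d. perturbations of $z^d$, answering a question of Brück and Büger [BB]. For $z^2+c_n$ this requires $|c_n|\le\delta<1/4$.

Their theory, including its version for maps expanding in the mean, needs all inverse branches to exist on balls of a fixed radius.

Less is known when critical orbits can approach the Julia set. Sumi obtained dimension bounds for semi-hyperbolic systems [Su1]. Extending Fornæss and Sibony [FS], he showed that $J$ almost surely has zero area when the kernel Julia set is empty [Su2], and he studied negativity of Lyapunov exponents [Su3]. For large classes of random quadratic polynomials, Lech and Zdunik proved total disconnectedness [LZ1] and computed $\dim_H\mu$ [LZ2]. Urbański and Zdunik treated the radial Julia sets of a non-hyperbolic exponential family [UZ]. For $z^2+c_n$ with $c_n$ uniform in a general disc $D(c,r)$, zero area is the best upper bound known to us. Watanabe [Wa, Question 5.7] asks how the dimension depends on $(c,r)$.

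### New results

A *Euclidean orbifold* is a function $\mathcal O:\hat{\mathbb C}\to\{1,2,\dots,\infty\}$ with $\sum_z(1-1/\mathcal O(z))=2$. It has between two and four *singular* points, meaning points with $\mathcal O(z)>1$. We call $\omega$ **flat** if there are Euclidean orbifolds $\mathcal O_n$ with
$$\mathcal O_{n+1}(f_n(z))=\deg_zf_n\cdot\mathcal O_n(z)\qquad\text{for all }n\in\mathbb Z,\ z\in\hat{\mathbb C}.$$
The constant flat sequences are the power, Chebyshev and Lattès maps.

**Theorem A.**

1. *Let $\omega\in\mathcal K^{\mathbb Z}$ be any sequence with $\dim_HJ=\dim_H\mu$. Then some weak limit of $\frac1n\sum_{k=0}^{n-1}\delta_{\theta^k\omega}$ is carried by flat sequences.*
2. *Let $\mathbb P$ be any ergodic shift-invariant probability on $\mathcal K^{\mathbb Z}$. Either almost every sequence is flat and $\dim_HJ=\dim_H\mu\in\{1,2\}$, or $\dim_HJ>\dim_H\mu$ almost surely.*

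**Corollary B.**

1. *Suppose a stationary ergodic sequence of polynomials in $\mathcal K$ has almost surely connected Julia set. Then almost surely $J$ is a round circle, a segment, or has dimension greater than one.*
2. *Let $f_n=z^2+c_n$, where $(c_n)$ is any bounded sequence with $\liminf\frac1n\sum_{k=0}^{n-1}|2c_{k+1}+c_k^2|>0$. Then $\dim_HJ>\dim_H\mu$. If $J$ is connected, then $\dim_HJ>1$.*

Now let the $f_n$ be i.i.d. with law $\tau$ on $\mathcal K$. Call $\tau$ **noisy** if its support contains a holomorphic family $(\varphi_c)_{c\in\mathbb D}$ such that $c\mapsto\varphi_c(z)$ is non-constant for every $z\in\hat{\mathbb C}$. If the support consists of polynomials, we require this only for $z\ne\infty$. No density is assumed. The postcritical set $X_n$ is the closure of the set of critical values of all the maps $f_{m,n}$, $m<n$.

**Theorem C.** *Let $\tau$ be noisy. Either $J=\hat{\mathbb C}$ almost surely, or the following statements hold, (a)–(c) almost surely.*

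*(a) The set $X_0$ has box dimension zero and is disjoint from $J$. There is a constant $\lambda>0$ such that $\min_JDf_{0,n}\ge e^{\lambda n}$ for all large $n$.*

*(b) For $t\in[0,2]$, the quantity $\frac1n\log\sum_{f_{0,n}(w)=z}Df_{0,n}(w)^{-t}$ converges to a constant $P(t)$, uniformly in $z\in J_n$. The function $P$ has a unique zero $h$, and*
$$\dim_H\mu<\dim_HJ=\dim_BJ=h<2 .$$

*(c) $\mathcal H^h(J)=0$ and $\mathcal P^h(J)=\infty$.*

*(d) On a weak neighbourhood of $\tau$ among the probabilities on $\mathcal K$, the almost sure dimension of $J$ is weakly continuous, and it is Lipschitz for the total variation distance.*

For polynomials the first alternative is impossible, so we obtain the following.

**Corollary D.** *For every $c\in\mathbb C$ and $r>0$, statements (a)–(c) hold for $z^2+c_n$ with $c_n$ independent and uniform in $D(c,r)$. The dimension $h(c,r)<2$ is locally Lipschitz on all of $\mathbb C\times(0,\infty)$.*

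Without noise, the dimension equals 2 at generic boundary points of the Mandelbrot set [Sh] and is discontinuous at $c=1/4$ [DSZ].

### Method

For Theorem A we attach to each sequence a canonical flat metric, with cone points on the postcritical set. In this metric the centred logarithmic derivatives are reverse martingale differences. If they do not vanish, a small tilt of $\mu$ raises its dimension. The argument does not use Zdunik's theorem. It borrows the d.s.h. functions of Dinh and Sibony [DS], Gordin's martingale decomposition [Go], the counting of univalent branches from [Ly, FLM], Mañé's local dimension argument [Mn], and the comparison of affine structures familiar from [Zd, My].

For Theorem C we show that noise forces contraction on average. A spanning-tree estimate then shows that the postcritical set is very thin. It depends only on the past and $J$ depends only on the future, so the two sets are disjoint.

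## 2. Potential theory

Distances and balls refer to the metric $|dz|/(1+|z|^2)$. Constants $C$ depend only on $\mathcal K$, and from §7 on also on $\tau$. Put $L=\max_{f\in\mathcal K}\max Df$. Let $R_f=\sum_z(\deg_zf-1)\delta_z$ and
$$\Lambda_f\phi(z)=\frac1{\deg f}\sum_{f(w)=z}\phi(w),$$
counting multiplicities. We write $R_n,\Lambda_n,\Lambda_{m,n}$ for these objects when $f=f_n$ or $f_{m,n}$.

Let $[z,a]\le1$ be the chordal distance and $U_a=\log[\cdot,a]\le 0$, so that $dd^cU_a=\delta_a-\sigma$. For unit vectors $Z,A\in\mathbb C^2$ above $z,a$ we have $[z,a]=|Z\wedge A|$. Let $F$ be a normalized homogeneous lift of $f\in\mathcal K$. Factoring the forms $A\mapsto F(A)\wedge Z$ and $\det F'$ gives
$$\sum_{f(w)=z}U_a(w)=U_{f(a)}(z)+b_f(a)+\tilde b_f(z),\qquad \log Df=\int U_a\,dR_f(a)+s_f. \tag{2.1}$$
Here $\tilde b_f$ is uniformly bounded, $b_f$ and $s_f$ are uniformly bounded in $C^2$, and $s_f$ depends continuously on $f$.

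Call a probability $\nu$ *regular* if $\sup_a\|U_a\|_{L^2(\nu)}\le A_0$, for a large constant $A_0$ fixed below. Regular measures form a weakly closed set containing $\sigma$. They give uniformly small mass to small balls, and
$$\nu\big(|U_a-\max(U_a,-M)|\big)\le A_0^2/M. \tag{2.2}$$

Let $\mathcal D$ be the space of functions $\phi=b+\int U_a\,d\rho(a)$, where $b\in\mathbb R$ and $\rho$ is a finite signed measure of total mass zero. We identify functions that agree almost everywhere for every regular measure. Then $b=\sigma(\phi)$ and $\rho=dd^c\phi$. Put $\|\phi\|=|\rho|(\hat{\mathbb C})$. The space $\mathcal D$ contains $U_a$, $\log Df$ and all $C^2$ functions.

**Lemma 2.1.** *Let $f\in\mathcal K$, $\phi\in\mathcal D$, $\eta\in C^2$, and let $\nu,\nu'$ be regular.*

*(a) $\|\phi-\nu(\phi)\|_{L^2(\nu')}\le C\|\phi\|$, and $\|\nabla\phi\|_{L^p(\sigma)}\le C_p\|\phi\|$ for $1\le p<2$.*

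*(b) $\Lambda_f\phi$ and $\phi\circ f$ lie in $\mathcal D$, and $dd^c\Lambda_f\phi=f_*dd^c\phi/\deg f$. Hence $\|\Lambda_f\phi\|\le\frac12\|\phi\|$.*

*(c) $\eta\phi\in\mathcal D$ and $\|\eta\phi\|\le C\|\eta\|_{C^2}(\|\phi\|+|\sigma(\phi)|)$.*

*(d) Every probability bounded above by $\frac32\Lambda_f^*\nu$ is regular.*

*Proof.* Part (a) is Minkowski's inequality, and (b) follows by integrating (2.1).

For (c), $dd^c(\eta U_a)$ is $\eta(a)\delta_a$ plus a density bounded by $C\|\eta\|_{C^2}/[\cdot,a]$. Its potential is continuous off $a$, so it equals $\eta U_a$ there up to a constant. Now integrate in $a$.

For (d), we have $\sum_wU_a(w)^2\le(\sum_wU_a(w))^2$. By (2.1), the $L^2$ norm of $U_a$ for the new measure is at most $\sqrt{3/4}\,(A_0+\sup|b_f|+\sup|\tilde b_f|)$. We fix $A_0$ so large that this is at most $A_0$. ∎

Consequently, for any regular $\nu_n$, the measures $\Lambda_{m,n}^*\nu_n$ converge as $n\to\infty$, uniformly in $\omega$, to one regular measure $\mu_m$. It depends continuously on $\omega$ and satisfies $\Lambda_m^*\mu_{m+1}=\mu_m$ and
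$$\|\Lambda_{m,n}\phi-\mu_m(\phi)\|_{L^2(\mu_n)}\le C2^{m-n}\|\phi\|. \tag{2.3}$$

**Lemma 2.2.** *(a) If a subsequence of $(f_{m,n})_n$ is normal on an open set, that set is $\mu_m$-null.*

*(b) $J_m=\operatorname{supp}\mu_m$, and $Df_{m,n}(z)\le C/\operatorname{dist}(z,J_m)$.*

*(c) Let $g$ be a univalent inverse branch of $f_{m,n}$ on $B(z,r)$, with $m<n$ and $r\le1$. Then $Dg(z)$ and $|\nabla\log Dg(z)|$ are at most $C/r$. Hence $Dg\asymp Dg(z)$ on $B(z,r/2)$, and $g(B(z,r/2))\supset B(g(z),rDg(z)/C)$.*

*Proof.* Part (a) holds because $\Lambda_{m,n}^*\sigma=d_{m,n}^{-1}(Df_{m,n})^2\sigma$.

By regularity, a set of $\mu_n$-measure at least $1/2$ contains three uniformly separated points. Off $\operatorname{supp}\mu_m$, the map $f_{m,n}$ omits $\operatorname{supp}\mu_n$. Montel's theorem and (a) give (b).

In (c), the image of $g$ has $\mu_m$-measure at most $1/2$, so Montel's theorem bounds $Dg$ by $C/r$ on $B(z,r/2)$. Thus $g(B(z,r/C))$ lies in a hemisphere, and Koebe's theorem applies. ∎

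**Normalized branches.** Let $g_j$ be univalent inverse branches on a domain $B\subset\mathbb C$, and let $z\in B$ satisfy $Dg_j(z)\to0$. Choose rotations $T_j$ with $T_jg_j(z)=0$, and put $G_j=T_jg_j/(T_jg_j)'(z)$. By (c), $T_jg_j\to0$ locally uniformly, and $(G_j)$ is normal with univalent limits. If $G_j\to G$, then
$$Dg_j/Dg_j(z)\to\hat DG/\hat DG(z)\ \text{ in }C^1_{\rm loc},\qquad\text{where }\hat DG(w)=|G'(w)|(1+|w|^2). \tag{2.4}$$

## 3. The canonical flat metric

Define
$$\kappa_n=\sum_{k<n}d_{k,n}^{-1}(f_{k,n})_*R_k,\qquad u_n=\int U_a\,d\kappa_n(a).$$
The measure $\kappa_n$ is atomic and depends continuously on the past $(f_k)_{k<n}$. Its mass is the telescoping sum $\sum_{k<n}(2d_k-2)/d_{k,n}=2$. So $e^{-u_n}$ times the spherical metric has curvature measure $2\pi\kappa_n$. By definition and the chain rule,
$$d_n\kappa_{n+1}=(f_n)_*(\kappa_n+R_n),\qquad (f_{m,n})_*R_{f_{m,n}}\le d_{m,n}\kappa_n. \tag{3.1}$$

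Put $\ell_n=\log Df_n$ and $\psi_n=\ell_n+u_n$. We have $dd^c\ell_n=R_n+2\sigma-2f_n^*\sigma$ and $dd^cu_n=\kappa_n-2\sigma$. So (3.1) gives
$$\Lambda_n\psi_n=u_{n+1}+\chi_n \tag{3.2}$$
for a constant $\chi_n$ with $|\chi_n|\le C$. Define
$$\xi_n=\ell_n+u_n-u_{n+1}\circ f_n-\chi_n .$$
The derivative of $f_n$ in the flat metrics has norm $e^{\chi_n+\xi_n}$, and
$$\Lambda_n\xi_n=0,\qquad dd^c\xi_n=R_n+\kappa_n-f_n^*\kappa_{n+1}.$$

With $\chi_{m,n}=\sum_{m\le k<n}\chi_k$, iterating (3.2) yields
$$\Lambda_{m,n}(\log Df_{m,n}+u_m)=u_n+\chi_{m,n}. \tag{3.3}$$
The integral of $(Df_{m,n})^{-2}$ against $\Lambda_{m,n}^*\sigma$ is $1/d_{m,n}$. Jensen's inequality and (3.3) therefore give
$$\chi_{m,n}\ge\tfrac12\log d_{m,n}-C. \tag{3.4}$$

**Lemma 3.1.** *The sequence $\omega$ is flat if and only if $f_n^*\kappa_{n+1}=\kappa_n+R_n$ for all $n$, that is, all $\xi_n$ vanish identically. In this case $\kappa_n=\sum_z(1-1/\mathcal O_n(z))\delta_z$. In particular, the flat sequences form a closed set.*

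*Proof.* If $\omega$ is flat, the measures $\kappa_n'=\sum(1-1/\mathcal O_n(z))\delta_z$ satisfy $f_n^*\kappa'_{n+1}=\kappa'_n+R_n$. Pushing forward gives the recursion in (3.1), which contracts differences by a factor of at least 2. Hence $\kappa'_n=\kappa_n$.

Conversely, put $\beta_n(z)=1-\kappa_n\{z\}\in[-1,1]$. The hypothesis says that $\beta_m(w)=\deg_wf_{m,n}\cdot\beta_n(z)$ whenever $f_{m,n}(w)=z$.

Suppose $\beta_n(z)<0$. Each preimage has $\kappa_m$-mass greater than 1, so there is only one. Then $\beta_m(w)=d_{m,n}\beta_n(z)<-1$ for $m\ll n$, which is impossible.

Suppose $\beta_n(z)>0$ is not the reciprocal of an integer. The local degrees are at most $1/\beta_n(z)$, so the number of preimages tends to infinity as $m\to-\infty$. Each has mass at least a fixed positive number, which is again impossible.

So $\mathcal O_n=1/\beta_n$ are the required orbifolds. ∎

## 4. Raising the dimension

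Let $D$ be a disc whose closure contains no critical value of $f$, let $\gamma_1\neq\gamma_2$ be inverse branches on $D$, and let $0\ne\phi\in C_c^\infty(D)$. A *switch for $f$* is a function $\eta$ equal to $\phi\circ f$ on $\gamma_1D$, to $-\phi\circ f$ on $\gamma_2D$, and to zero elsewhere. It is smooth and $\Lambda_f\eta=0$. Put
$$\Delta(\omega)=\sup\big\{\mu_0(\eta\psi_0)/\|\eta\|_{C^2}:\ \eta\text{ a switch for }f_0\big\}\in[0,C].$$

A switch persists, continuously in $C^2$, when $f_0$ is perturbed. By (2.1) and (2.2), the corresponding quotient is continuous in $\omega$. So $\Delta$ is lower semicontinuous. If $\Delta(\omega)=0$, then $\psi_0$ is constant on $\mu_1$-almost every fibre of $f_0$. Hence
$$\Delta(\omega)=0\ \Longrightarrow\ \xi_0=0\quad\mu_0\text{-a.e.} \tag{4.1}$$

**Proposition 4.1.** *For every $\omega\in\mathcal K^{\mathbb Z}$,*
$$\dim_H\mu=\liminf_{n\to\infty}\frac{\log d_{0,n}}{\chi_{0,n}},\qquad \dim_HJ\ge\dim_H\mu+\frac1C\liminf_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\Delta(\theta^k\omega)^2 .$$

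*Proof.* **Step 1: tilted measures.** Let $\Delta_n=\Delta(\theta^n\omega)$, and let $\epsilon\ge0$ be small in terms of $\mathcal K$. Put $\epsilon_n=\epsilon\Delta_n$. Choose $\eta_n$, either zero or a switch for $f_n$, with
$$\|\eta_n\|_{C^2}=\epsilon_n,\qquad\mu_n(\eta_n\psi_n)\ge\tfrac12\epsilon\Delta_n^2.$$
There are regular probabilities $\nu_n$ on $J_n$, $n\geq 0$, such that
$$\nu_n=(1-\eta_n)\tilde\nu_n,\qquad\text{where }\tilde\nu_n=\Lambda_n^*\nu_{n+1}.$$
To construct them, run this recursion backwards from $\mu_N$ and take a diagonal limit as $N\to\infty$. Lemma 2.1(d) gives regularity. Since $\Lambda_n\eta_n=0$, we have $\tilde\nu_n(\eta_n)=0$ and $(f_n)_*\nu_n=\nu_{n+1}$.

For $\phi\in\mathcal D$, Lemma 2.1(a) gives $|\nu_n(\phi)-\nu_{n+1}(\Lambda_n\phi)|=|\tilde\nu_n(\eta_n\phi)|\le C\epsilon_n\|\phi\|$. Iterating,
$$|\tilde\nu_n(\phi)-\mu_n(\phi)|\le C\bar\epsilon_n\|\phi\|,\qquad\text{where }\bar\epsilon_n=\sum_{k\ge n}2^{n-k}\epsilon_k. \tag{4.2}$$

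**Step 2: entropy and exponent.** Put
$$Y_n=\sum_{k=0}^{n-1}\nu_k(\ell_k),\qquad H_n=\log d_{0,n}-\sum_{k=0}^{n-1}\nu_k(\log(1-\eta_k)),\qquad\Sigma_n=\sum_{k=0}^{n-1}\Delta_k^2.$$
The inequality $(1-x)\log(1-x)\le-x+x^2$ gives $H_n\ge\log d_{0,n}-\epsilon^2\Sigma_n$. By (3.2),
$$\nu_k(\ell_k)=\chi_k+\nu_{k+1}(u_{k+1})-\nu_k(u_k)-\tilde\nu_k(\eta_k\psi_k).$$
By (4.2) and Lemma 2.1(c), $\tilde\nu_k(\eta_k\psi_k)\ge\frac12\epsilon\Delta_k^2-C\epsilon_k\bar\epsilon_k$. Also $\sum_{k=0}^{n-1}\epsilon_k\bar\epsilon_k\le2\epsilon^2\Sigma_n+C$ and $|\tilde\nu_k(\eta_k\psi_k)|\le C\epsilon$. For small $\epsilon$, using (3.4), we obtain
$$Y_n\le\chi_{0,n}-\tfrac\epsilon4\Sigma_n+C,\qquad \tfrac14(n-k)-C\le Y_n-Y_k\le C(n-k)\quad(0\le k\le n). \tag{4.3}$$

**Step 3: a law of large numbers.** Write $z_k=f_{0,k}(z)$. The operator $\tilde\Lambda_n\phi=\Lambda_n((1-\eta_n)\phi)$ fixes constants. By Lemma 2.1(b,c), $\|\tilde\Lambda_n\phi\|\le\frac34\|\phi\|$ for small $\epsilon$. Moreover $\nu_n(\phi\cdot\phi'\circ f_n)=\nu_{n+1}(\phi'\tilde\Lambda_n\phi)$.

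So if $\sup\|\phi_k\|<\infty$, the variables $\phi_k(z_k)$ have covariances $O((3/4)^{|k-l|})$ under $\nu_0$. Chebyshev's inequality and Borel–Cantelli show that their centred sums are almost surely $o(n)$ along $n=j^2$. The same argument handles the gaps, since the sum of the absolute values of the centred terms between $j^2$ and $(j+1)^2$ has second moment $O(j^2)$. Thus for $\nu_0$-almost every $z$,
$$\log Df_{0,n}(z)=Y_n+o(n),\qquad\prod_{k=0}^{n-1}\frac{1-\eta_k(z_k)}{d_k}=e^{-H_n+o(n)}. \tag{4.4}$$
In particular $\ell_n(z_n)=o(n)$.

**Step 4: local dimension.** Fix such a $z$ and $\delta>0$. Let $B_n=B(z,r_n)$ with $r_n=e^{-Y_n-\delta n}$. By (4.3) and (4.4), uniformly in $k\le n$,
$$r_nDf_{0,k}(z)\le e^{-\delta n+o(n)},\qquad Df_k(z_k)\ge e^{-o(n)}.$$
A map $f\in\mathcal K$ multiplies distances in $B(w,r)$ by $Df(w)+O(r)$. By induction on $k\le n$, the map $f_{0,k}$ multiplies distances in $B_n$ by $(1+o(1))Df_{0,k}(z)$, since each step adds a relative error at most $e^{-\delta n+o(n)}$.

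So for large $n$, the map $f_{0,n}$ is injective on $B_n$, all intermediate images are exponentially small, and $f_{0,n}B_n\supset B(z_n,e^{-2\delta n})$. By (4.4),
$$\nu_0(B_n)=e^{-H_n+o(n)}\,\nu_n(f_{0,n}B_n).$$
Cover the sphere by $Ce^{4\delta n}$ balls of radius $e^{-2\delta n}/2$. This shows that the set of $w$ with $\nu_n(B(w,e^{-2\delta n}))<e^{-5\delta n}$ has $\nu_n$-measure at most $Ce^{-\delta n}$. By Borel–Cantelli, $e^{-5\delta n}\le\nu_n(f_{0,n}B_n)\le1$ eventually, for almost every $z$.

Since $\log r_{n+1}/\log r_n\to1$ and $\delta$ is arbitrary, the lower local dimension of $\nu_0$ equals $\liminf H_n/Y_n$ almost everywhere. This number is therefore $\dim_H\nu_0$.

**Step 5: conclusion.** For $\epsilon=0$ we have $\nu_0=\mu$ and $Y_n=\chi_{0,n}+O(1)$, which proves the first formula. The ratio $a_n=\log d_{0,n}/\chi_{0,n}$ lies in $[1/C,C]$ for large $n$. For a fixed small $\epsilon>0$,
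$$H_n-a_nY_n\ge(a_n\epsilon/4-\epsilon^2)\Sigma_n-C\ge\Sigma_n/C-C .$$
Dividing by $Y_n\asymp n$ proves the inequality. ∎

## 5. Rigidity

**Proposition 5.1.** *Let $\mathbb P$ be shift-invariant. Suppose that for almost every $\omega$ we have $\xi_0=0$ $\mu_0$-a.e. Then almost every $\omega$ is flat.*

*Proof.* Fix a typical $\omega$, so that $\xi_n=0$ $\mu_n$-a.e. for every $n$. By invariance and Lemma 3.1, it suffices to prove that $\nabla\xi_{-1}=0$ $\sigma$-a.e.

**Step 1: reduction.** Let $\pi_z$ be the law of the backward orbit $(z_m)_{m\le0}$ in which $z_0=z$ and $z_m$ is a uniformly chosen $f_m$-preimage of $z_{m+1}$. If $z$ is not an atom of $\kappa_0$, each orbit defines germs $g_m$ of inverse branches of $f_{m,0}$. Put
$$\mathcal N_m=-\nabla\log Dg_m(z)=\sum_{m\le k<0}\nabla(\ell_k\circ g_k)(z).$$
For $q>2$, a change of variables and Hölder's inequality give
$$\iint|\nabla(\ell_k\circ g_k)|\,d\pi_z\,d\sigma=\frac1{d_{k,0}}\int|\nabla\ell_k|\,Df_{k,0}\,d\sigma\le C_q\,d_{k,0}^{-1+1/q}L^{|k|(1-2/q)}.$$
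Here we used $\int (Df_{k,0})^2d\sigma=d_{k,0}$. For $q$ close to 2 the bound is summable. So $\mathcal N_m$ converges, almost everywhere and in $L^1$, to a limit $\mathcal N$.

Let $\gamma$ be a local inverse branch of $f_{-1}$. By (3.3), the conditional mean of $\mathcal N_m$ given $z_{-1}=\gamma(z)$ is the gradient of $(\psi_{-1}-\Lambda_{m,-1}u_m)\circ\gamma$. Since $\|\Lambda_{m,-1}u_m\|\to0$, the conditional mean of $\mathcal N$ is $\nabla(\psi_{-1}\circ\gamma)$. Also $\xi_{-1}\circ\gamma=\psi_{-1}\circ\gamma-\Lambda_{-1}\psi_{-1}$. So it suffices to show that **$\mathcal N$ is $\pi_z$-almost surely constant, for $\sigma$-almost every $z$.**

**Step 2: limit charts.** Fix a non-atom $z$ at which $\mathcal N_m$ converges $\pi_z$-almost surely, and fix $\epsilon>0$. Join $z$ to a point of $J_0$ by a circular arc containing no atom of $\kappa_0$. A thin Jordan neighbourhood $B$ of this arc has $\kappa_0(B)<\epsilon$. After a rotation, $B\subset\mathbb C$.

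A component of $f_{m,0}^{-1}B$ of degree $k\ge2$ contains at least $k-1\ge k/2$ critical points. By (3.1), the backward orbits for which every $g_m$ extends univalently to $B$ have probability at least $1-2\epsilon$. Let $\pi$ be the resulting measure on these sequences $g=(g_m)$. It is the same for every base point in $B$.

Distinct branches have disjoint images, so $\int\sigma(g_mB)\,d\pi\le1/d_{m,0}$. By Lemma 2.2(c), $Dg_m\to0$ locally uniformly for $\pi$-almost every $g$. By Step 1 and Fubini's theorem, $\nabla\log Dg_m$ also converges almost everywhere on $B$. So the normalized branches $G_m$ have only one limit $G$, and $\mathcal N=-\nabla\log\hat DG(z)$. We show that $G$ is $\pi$-almost surely independent of $g$. As $\epsilon$ is arbitrary, this will finish the proof.

**Step 3: $|G'|$ on the Julia set.** The hypothesis gives, for $\mu_0$-almost every $w\in B$,
$$\log Dg_m(w)+u_0(w)=u_m(g_mw)-\chi_{m,0}.$$
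The image of $\mu_0|_B\times\pi$ under $(w,g)\mapsto g_mw$ is at most $\mu_m$. By (2.2), $u_m$ is within $C/M$ in $L^1(\mu_m)$ of a function whose Lipschitz constant depends only on $M$. Therefore $u_m(g_mw)-u_m(g_mw')\to0$ in measure for $\mu_0|_B\times\mu_0|_B\times\pi$.

By (2.4), for almost every $g$ the function $\log\hat DG+u_0$ is $\mu_0$-a.e. constant on $B$. So for almost every pair of limits $G,\tilde G$,
$$|\tilde G'/G'|\text{ is constant on }J_0\cap B. \tag{5.1}$$
The set $J_0$ has no isolated points. If $\tilde G'/G'$ is non-constant, then some non-empty relatively open part of $J_0$ lies on a regular analytic arc. When no such part exists, $\tilde G=G$ and we are done.

**Step 4: the case of arcs.** Let $\mathcal A_n$ be the set of points of $J_n$ near which $J_n$ lies on a regular analytic arc, and assume $\mathcal A_0\neq\emptyset$. Up to a finite set, $\mathcal A_0=f_{0,n}^{-1}\mathcal A_n$. For smooth $\phi$, (2.3) gives
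$$\mu_0(\phi1_{\mathcal A_0})=\mu_n(1_{\mathcal A_n}\Lambda_{0,n}\phi)\to\mu_0(\mathcal A_0)\mu_0(\phi).$$
Hence $\mu_0(\mathcal A_0)=1$.

For $w\in J_n$, let $k_n(w)\in[0,\infty]$ be the upper limit of the geodesic curvatures of the circles through three distinct points of $J_n$ tending to $w$. This is a Borel function of $(\omega,w)$. On $\mathcal A_n$ it is the curvature of the arc.

For every $j$ there is an integer $M$ with $\mu_0\{k_0>M\}<1/j$. By Poincaré recurrence, applied to these countably many events, $\mu_m\{k_m>M\}<1/j$ for infinitely many $m<0$. By Fatou's lemma, $\liminf_{m\to-\infty}k_m(g_mw)<\infty$ for $(\mu_0|_B\times\pi)$-almost every $(w,g)$.

Fix an analytic arc $\Gamma\subset B$ containing a non-empty relatively open part $J'$ of $J_0$. The map $G_m$ is $T_mg_m$ followed by a magnification whose factor tends to infinity. So $G(\Gamma)$ has zero curvature at $G(w)$ for almost every $w\in J'$. By analyticity, $G(\Gamma)$ is straight. The same holds for $\tilde G$, so $\tilde G'/G'$ has constant argument on $\Gamma$. By (5.1) it is constant on $J'$, and hence on $B$. Thus $\tilde G=G$. ∎

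**Proof of Theorem A.** (1) By Proposition 4.1, the averages of $\Delta(\theta^k\omega)^2$ tend to zero along a subsequence. Let $\mathbb P$ be a limit of the empirical measures along it. Lower semicontinuity gives $\int\Delta^2d\mathbb P=0$. Now apply (4.1) and Proposition 5.1.

(2) If $\int\Delta^2d\mathbb P>0$, Birkhoff's theorem and Proposition 4.1 give the strict inequality. Otherwise almost every sequence is flat, and it remains to compute the dimensions.

Suppose $\mathcal O_0$ never takes the value $\infty$. Then the flat metrics have finite areas $a_n$, and $e^{2\chi_{0,n}}a_0=d_{0,n}a_n$. Birkhoff's theorem and recurrence give $\log d_{0,n}/\chi_{0,n}\to2$, so $\dim_H\mu=2$.

Otherwise the signature of $\mathcal O_0$ is $(\infty,\infty)$ or $(2,2,\infty)$. By recurrence there are $n_j\to\infty$ such that $\mathcal O_{n_j}$ has the same signature and $\kappa_{n_j}\to\kappa_0$. Choose convergent Möbius coordinates placing the singular points at $0,\infty$ or at $\pm1,\infty$. In these coordinates $f_{0,n_j}$ is $b_jz^{\pm d_{0,n_j}}$ or, up to sign, a Chebyshev polynomial. Pulling back area shows that the non-atomic measure $\mu$ is the uniform measure on a circle or the arcsine law. Both dimensions equal 1. ∎

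**Proof of Corollary B.** If $J$ is connected, then $\dim_H\mu=1$, by Makarov's theorem that harmonic measure of a simply connected domain has dimension one [Mk]. For polynomials, $\kappa_n\{\infty\}=1$. So in the flat case the coordinates above can be taken affine, and (1) follows.

For (2), by Theorem A(1) it suffices to show that flat sequences satisfy $2c_{n+1}+c_n^2=0$. The signature is the same for all $n$.

For signature $(\infty,\infty)$, the finite singular point $p_{n+1}$ of $\mathcal O_{n+1}$ has $p_n$ as its only preimage. So $p_n=0$ and $c_n=p_{n+1}=0$ for all $n$.

For signature $(2,2,\infty)$, one finite singular point of $\mathcal O_{n+1}$ is $c_n$. The two preimages of the other are the finite singular points of $\mathcal O_n$. These are opposite, so they are $\pm c_{n-1}$. Hence $c_{n-1}^2+c_n=-c_n$. ∎

## 6. Noise forces contraction on average

From now on the maps are independent. Call $\tau$ *contracting* if $\sup_z\mathbb E\log Df_{0,N}(z)<0$ for some $N$. The use of the hyperbolic metric below is in the spirit of [FS, Su2].

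**Proposition 6.1.** *If $\tau$ is noisy, then either $J=\hat{\mathbb C}$ almost surely or $\tau$ is contracting.*

*Proof.* The event $J=\hat{\mathbb C}$ is invariant, so assume it has probability zero. By recurrence, almost surely some disc misses infinitely many $J_n$, $n>0$. The corresponding $f_{0,n}$ are normal on the interior of $J$. By Lemma 2.2, this interior is empty.

Suppose $\tau$ is not contracting. Choose points $x_N$ with $\mathbb E\log Df_{0,N}(x_N)\ge-1$. Take a weak limit of the averages of the laws of $f_{0,k}(x_N)$, $0\le k<N$. It is a stationary measure. By upper semicontinuity, it has an ergodic component $m$ with
$$\int\ell\,d(\tau^{\mathbb N}\times m)\ge0,\qquad\text{where }\ell(\omega,z)=\log Df_0(z).$$
In particular $\ell$ is integrable, and $m\{\infty\}=0$ in the polynomial case. The skew product $T(\omega,z)=(\theta\omega,f_0z)$ preserves $\tau^{\mathbb N}\times m$ and is ergodic [Ki].

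The support of $m$ is invariant under every $\varphi_c$, so it has non-empty interior. Therefore the invariant set $\{(\omega,z):z\in J\}$ cannot have full measure, and it is null.

We use the following fact twice.

(∗) *If $W$ is finite and measurable and $e=W-W\circ T-\ell\ge0$, then $e=0$ a.e.*

Indeed, the Birkhoff sums of $e+\ell$ equal $W-W\circ T^n$, which is bounded along a subsequence by recurrence. So $\int e=-\int\ell\le0$.

Let $W(\omega,z)$ be the logarithm of the density of the hyperbolic metric of $\hat{\mathbb C}\setminus J$ at $z$. The Schwarz lemma and (∗) give $W=\ell+W\circ T$.

For real $t$ put $\phi(z)=\mathbb E\,e^{itW(\cdot,z)}$. The conditional expectation of $e^{itW}$ given $z,f_0,\dots,f_{n-1}$ equals $Df_{0,n}(z)^{it}\phi(f_{0,n}z)$. By stationarity this martingale has constant $L^2$ norm, so it is constant in $n$. Its limit is $e^{itW}$. Hence $W$ depends only on $z$, almost everywhere.

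The set $J$ contains three uniformly separated points, so $W\to\infty$ uniformly as $\operatorname{dist}(z,J)\to0$. Thus for $m$-almost every $z$ there is $r>0$ such that $B(z,r)\cap J=\emptyset$ almost surely. By Lemma 2.2(b) and continuity, the whole semigroup generated by $\operatorname{supp}\tau$ is normal near $z$. So $m$ is carried by the Fatou set of this semigroup, which is open, forward invariant and hyperbolic.

Let $\varrho$ be its hyperbolic density, and apply (∗) to $\log\varrho$. For $m$-almost every $z$ we get $Df(z)\varrho(f(z))=\varrho(z)$ for $\tau$-almost every $f$, and hence for all $f\in\operatorname{supp}\tau$. In local coordinates,
$$c\mapsto\log|\varphi_c'(z)|+\log\varrho(\varphi_c(z))$$
is therefore constant. The first term is harmonic, and the logarithm of a hyperbolic density has strictly positive Laplacian. So $\varphi_c(z)$ is constant in $c$, a contradiction. ∎

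## 7. Contraction forces hyperbolicity

Let $\tau$ be contracting. By compactness, $\max_z\mathbb E\max(\log Df_{0,N}(z),-M)<0$ for some $M$. Expanding the exponential gives $s\in(0,1)$ with $\max_z\mathbb E\,Df_{0,N}(z)^s<1$.

Write $\operatorname{Lip}_F(z)=\max_{\bar B(z,r_0)}DF$. By continuity there are a small $r_0>0$, a number $\vartheta=e^{-2\lambda N}<1$ and a weak neighbourhood $\mathcal U$ of $\tau$ such that
$$\mathbb E\operatorname{Lip}_F(z)^s\le\vartheta\quad\text{for all }z, \tag{7.1}$$
whenever $F$ is a composition of $N$ independent maps with laws in $\mathcal U$.

Call an independent sequence in $\mathcal K$ *admissible* if all but at most two of its laws lie in $\mathcal U$. All constants in this section are uniform over admissible sequences. The two exceptions will let us freeze coordinates.

**Lemma 7.1.** *For all $z$, all $m<n$ and all $r>0$,*
$$\mathbb E\,Df_{m,n}(z)^s\le Ce^{-2\lambda(n-m)},\qquad\mathbb P(\operatorname{dist}(z,J_m)<r)\le Cr^s.$$

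*Proof.* Take $m=0$. Let $F_j=f_{jN,(j+1)N}$ and $\Pi_k=\prod_{j=0}^{k-1}\operatorname{Lip}_{F_j}(f_{0,jN}z)$. By (7.1), each block multiplies the conditional expectation of $\Pi_k^s$ by at most $\vartheta$, apart from at most two blocks where the factor is at most $L^N$. This proves the first bound.

The maximal inequality for supermartingales gives $\mathbb P(\sup_k\Pi_k>r_0/r)\le Cr^s$. Outside this event, induction shows that every $f_{0,kN}(B(z,r))$ lies in a ball of radius $r\Pi_k\le r_0$. Then $B(z,r)$ misses $J_0$. ∎

Let $\operatorname{pk}(X,r)$ be the largest number of points of $X$ at mutual distances greater than $r$. For $0<a<s$ put
$$\Phi_n=\sup_{0<r\le1}r^a\operatorname{pk}(X_n,r),\qquad\delta_n=\min(1,\operatorname{dist}(X_n,J_n)).$$

**Lemma 7.2.** *$\mathbb E\Phi_n\le C_a$ and $\mathbb P(\delta_n<r)\le C_ar^{s-a}$. In particular, almost surely $X_n$ has box dimension zero and misses $J_n$.*

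*Proof.* For a finite set $V$, let $\mathcal T(V)$ be the minimum of $\sum\operatorname{dist}(x,y)^a$ over spanning trees of $V$, where the sum runs over the edges $\{x,y\}$.

A minimal tree has at most $Cr_0^{-2}$ edges longer than $r_0$. To see this, delete those edges. Points in different components are more than $r_0$ apart, since otherwise exchanging an edge would improve the tree.

Let $F$ be as in (7.1) and independent of $V$, and let $CV(F)$ be its set of critical values. Map the minimal tree forward by $F$ and attach these boundedly many values. By Jensen's inequality, the weight of each short edge contracts in expectation by $\vartheta^{a/s}$. The long edges and the new edges have bounded total weight. So
$$\mathbb E\big[\mathcal T(F(V)\cup CV(F))\mid V\big]\le\vartheta^{a/s}\mathcal T(V)+C.$$
For an exceptional or incomplete block the same holds with $L^N$ in place of $\vartheta^{a/s}$. Since $CV(F\circ H)=F(CV(H))\cup CV(F)$, we get $\mathbb E\,\mathcal T(CV(f_{m,n}))\le C_a$ for all $m<n$.

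The function $\operatorname{dist}^a$ is a metric. Walking around the tree therefore shows that $r^a\operatorname{pk}(V,r)\le1+2\mathcal T(V)$ for $r\le 1$. Monotone convergence as $m\to-\infty$ gives $\mathbb E\Phi_n\le C_a$.

Finally, $X_n$ depends only on $(f_k)_{k<n}$ and $J_n$ only on $(f_k)_{k\ge n}$. Condition on the past, cover $X_n$ by at most $\Phi_nr^{-a}$ closed balls of radius $r$, and apply Lemma 7.1 to their centres. ∎

For $t\in[0,2]$ define
$$S_{m,n}(z)=\sum_{f_{m,n}(w)=z}Df_{m,n}(w)^{-t},\qquad Q_{m,n}=\int\log S_{m,n}\,d\sigma.$$
Let $Z_{m,n}$ and $I_{m,n}$ be the maximum and minimum of $S_{m,n}$ on $J_n$. We have
$$S_{m,n}\ge L^{-2(n-m)},\qquad e^{Q_{m,n}}\le\int S_{m,n}\,d\sigma=\int(Df_{m,n})^{2-t}d\sigma\le L^{2(n-m)}. \tag{7.2}$$

Fix $q=2+s/4$, its conjugate exponent $p<2$, and $a<\min(2-p,s/2)$. The next lemma is a Harnack inequality of the kind Przytycki used for tree pressure [Pr].

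**Lemma 7.3.** *Let $K_n=C(\Phi_n+\delta_n^{-s/4})$ with $C$ large. Then $\mathbb EK_n$ is bounded, and for $l\le m\le n$,*
$$|\log S_{m,n}-Q_{m,n}|\le K_n\ \text{ on }J_n,\qquad|Q_{l,n}-Q_{l,m}-Q_{m,n}|\le K_m+2K_n. \tag{7.3}$$

*Proof.* Lemma 7.2 bounds the expectation. By Lemma 2.2(c), $|\nabla\log S_{m,n}|\le C/\operatorname{dist}(\cdot,X_n)$. Integrate along the geodesic from $z\in J_n$ to $y$, and average over $y$ in polar coordinates. This gives
$$|\log S_{m,n}(z)-Q_{m,n}|\le C\int\frac{d\sigma(w)}{\operatorname{dist}(w,X_n)\operatorname{dist}(w,z)}.$$
Geodesics meeting $X_n$ cause no difficulty, since the bound along them is infinite.

The ball $B(z,\delta_n/2)$ contributes at most $C$. By Young's inequality, the rest of the integral is at most
$$\int\operatorname{dist}(w,X_n)^{-p}d\sigma+\int_{\operatorname{dist}(w,z)\ge\delta_n/2}\operatorname{dist}(w,z)^{-q}d\sigma\le C\Phi_n+C\delta_n^{2-q}.$$
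Here we used that the $r$-neighbourhood of $X_n$ has area at most $C\Phi_nr^{2-a}$.

The second inequality follows from the first and the identity $S_{l,n}(z)=\sum_{f_{m,n}(w)=z}Df_{m,n}(w)^{-t}S_{l,m}(w)$. ∎

Taking $t=2-s$ in (7.2) and (7.3), we obtain
$$\max_{J_m}(Df_{m,n})^{-(2-s)}\le Z_{m,n}\le e^{K_n}\int(Df_{m,n})^s\,d\sigma. \tag{7.4}$$
By Lemma 7.1 and Borel–Cantelli, the last integral is almost surely at most $e^{-(2\lambda-o(1))(n-m)}$ as $n-m\to\infty$ with one end fixed.

For an i.i.d. sequence with law in $\mathcal U$, the sequence $K_n$ is stationary and integrable, so $K_n=o(n)$ and $\log\delta_n=o(n)$. Hence $\min_JDf_{0,n}\ge e^{\lambda n}$ eventually. With Lemma 7.2, this proves **Theorem C(a)**. For every admissible sequence, (7.4) also gives
$$\min_{J_{-n}}Df_{-n,0}\to\infty\quad\text{almost surely.} \tag{7.5}$$

## 8. Bowen's formula and dependence on the law

Let the maps be i.i.d. with any law in $\mathcal U$.

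**The pressure.** The family $Z_{m,n}$ is submultiplicative and $I_{m,n}$ is supermultiplicative. By Kingman's theorem and (7.3), $\frac1n\log Z_{0,n}$ and $\frac1n\log I_{0,n}$ converge almost surely to the same constant $P(t)$. By (7.3), $\mathbb EQ_{0,n}$ is additive in $n$ up to a bounded error. Hence
$$|\mathbb EQ_{0,n}-nP(t)|\le C. \tag{8.1}$$
Expansion gives $-(t'-t)\log L\le P(t')-P(t)\le-\lambda(t'-t)$ for $t<t'$. Also $P(0)\ge\log2$, and $P(2-s)\le-2\lambda$ by (7.4). So $P$ has a unique zero $h$, and $0<h<2-s$.

**Upper bound.** Fix $t\in(h,2]$. Cover each $J_n$ by $C\delta_n^{-2}$ balls $B(z,\delta_n/2)$ with $z\in J_n$. All inverse branches of $f_{0,n}$ are univalent on the doubled balls.

Given $r<1$ and $w\in J$, let $n$ be the first time at which $Df_{0,n}(w)\ge1/r$. Then $w$ lies in a set $g(B(z,\delta_n/2))$ with $Dg(z)\asymp r$, and this set has diameter at most $Cr$. The total number of such sets is at most
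$$Cr^{-t}\sum_{n\geq 1}\delta_n^{-2}Z_{0,n}.$$
The series converges because $P(t)<0$. So $\overline{\dim}_BJ\le h$.

**Lower bound.** Take $t=h$ and points $y_n\in J_n$. Let $\nu$ be a weak limit of the probabilities
$$S_{0,n}(y_n)^{-1}\sum_{f_{0,n}(w)=y_n}Df_{0,n}(w)^{-h}\delta_w.$$
For $w\in J$ put $r_k(w)=\delta_k/(C\,Df_{0,k}(w))$. By Lemma 2.2(c), $f_{0,k}$ is injective with bounded distortion on $B(w,r_k(w))$. Since $S_{0,n}(y_n)\ge I_{0,k}S_{k,n}(y_n)$, it follows that
$$\nu(B(w,r_k(w)))\le C\,Df_{0,k}(w)^{-h}/I_{0,k}\le C\,\delta_k^{-h}r_k(w)^h/I_{0,k}. \tag{8.2}$$
Here $\delta_k^{-h}/I_{0,k}=e^{o(k)}$, $r_k\le e^{-\lambda k}$ for large $k$, and $r_{k+1}\ge e^{-o(k)}r_k$. Given a small $r$, apply (8.2) to the last $k$ with $r_k\ge r$. We get $\nu(B(w,r))\le r^{h-o(1)}$, so $\dim_HJ\ge h$.

**A noisy law is not flat.** Suppose that almost every sequence for the noisy law $\tau$ is flat. By Lemma 3.1, every sequence in $\operatorname{supp}\tau$ is then flat. Take $f_0=\varphi_c$ and $f_n=\varphi_0$ for $n\ne0$. The orbifold $\mathcal O_0$ does not depend on $c$. Let $x\ne\infty$ be one of its singular points.

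The point $\varphi_0^{\circ3}(\varphi_c(x))$ is singular for $\mathcal O_4$. It must be a critical value of $\varphi_0^{\circ3}$, since otherwise $\mathcal O_1$ would have at least eight singular points. So $\varphi_c(x)$ takes finitely many values, a contradiction. Theorem A now gives $\dim_H\mu<h$, which completes **Theorem C(b)**.

**Proof of Theorem C(d).** By (7.2), the functions $\log S_{0,n}$ are uniformly integrable for fixed $n$. So $Q_{0,n}$ is continuous in $(f_0,\dots,f_{n-1})$. By (8.1), $P(t)$ is a uniform limit of weakly continuous functions on $\mathcal U$, and hence is weakly continuous.

Given $\tau',\tau''\in\mathcal U$, change the laws of $f_0,\dots,f_{n-1}$ from $\tau'$ to $\tau''$ one at a time. Each intermediate sequence, with $f_k$ frozen at any $f\in\mathcal K$, is admissible. By (7.2) and (7.3),
$$\mathbb E[Q_{0,n}\mid f_k=f]=\mathbb EQ_{0,k}+\mathbb EQ_{k+1,n}+O(1),$$
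uniformly in $f$. The first two terms do not involve $f$. So each change moves $\mathbb EQ_{0,n}$ by at most $C\|\tau'-\tau''\|_{TV}$. Therefore
$$|P_{\tau'}(t)-P_{\tau''}(t)|\le C\|\tau'-\tau''\|_{TV}.$$
Since $P$ decreases at rate at least $\lambda$, both assertions pass to its zero. ∎

## 9. Hausdorff and packing measure

We prove Theorem C(c). Here $\tau$ is noisy and contracting, and $t=h$.

Let $\mathcal M$ be $\mathcal H^h$ or $\mathcal P^h$. The function $\mathcal M$ on compact sets is universally measurable [MM], so $\mathcal M(J)$ is a random variable. Conformality gives
$$\mathcal M(J_m)=\int_{J_n}S_{m,n}\,d\mathcal M. \tag{9.1}$$
By ergodicity, $\mathcal M(J)$ is almost surely zero, almost surely infinite, or almost surely positive and finite. We show that $\mathcal H^h(J)<\infty$ and $\mathcal P^h(J)>0$, and then exclude the third case.

**Step 1: one-sided bounds.** Fix $M$ with $\mathbb P(K_0\le M)>0$, and call $n$ *good* if $K_n\le M$. The event that $Q_{0,n}\to+\infty$ along good times is invariant, by (7.3).

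Suppose it has probability one. Then there are $n_0$ and a set $E\subset\{K_0\le M\}$ of positive probability on which $I_{0,n}\ge2$ for all good $n\ge n_0$. Cut the orbit of $\omega$ at every $n_0$-th visit to $E$. Supermultiplicativity gives $P(h)>0$, which is false. The same argument with $Z_{0,n}$ excludes $Q_{0,n}\to-\infty$ along good times.

So $Z_{0,n}$ is bounded along some sequence of good times. Pulling back the covers from §8 gives
$$\mathcal H^h(J)\le C\liminf\delta_n^{-2}Z_{0,n}<\infty.$$
Likewise $I_{0,n}$ is bounded below along a sequence of good times. By (8.2), $\liminf_{r\to0}\nu(B(w,r))/r^h$ is bounded on $J$. The density theorem for packing measure [Mt, Chapter 6] gives $\mathcal P^h(J)>0$.

**Step 2: distant coordinates have no influence.** Suppose that $0<\mathcal M(J)<\infty$ almost surely. The random variable $\log\mathcal M(J)$ can be approximated in probability by functions of finitely many coordinates. So the effect of resampling $f_n$ and $f_{n+1}$ tends to zero in probability.

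Let $\Psi_n(F)$ be the value of $\log\mathcal M(J_{-n})$ when $f_1\circ f_0$ is replaced by $F$. By stationarity, $\Psi_n(F)-\Psi_n(F')\to0$ in probability, where $F,F'$ are independent copies of $f_1\circ f_0$. Pass to a subsequence along which the convergence is almost sure.

Recentre the family $(\varphi_c)$ so that the rational vector field
$$\mathbf v=\frac{\partial_c\varphi_c|_{c=0}}{\varphi_0'}\,\partial_z$$
is not zero. For $\zeta=(c,c')$ put $F_\zeta=\varphi_{c'}\circ\varphi_c$. Fix typical maps $(f_k)_{k\ne0,1}$ and set $f_0=f_1=\varphi_0$. This is a realization of an admissible sequence, so $K_0,K_2<\infty$ and (7.5) holds. Constants may now depend on these fixed maps.

Consider triples $(z,\gamma,g)$, where $z\in J_2$, $\gamma$ is an inverse branch of $F_0$ at $z$, and $g$ is an inverse branch of $f_{-n,0}$ on $B(\gamma z,\delta_0)$. Let $p_n$ be the probability on triples proportional to $D(g\circ\gamma)(z)^h\,d\mathcal M(z)$.

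For $F$ in a small neighbourhood of $F_0$, each $\gamma$ continues holomorphically to an inverse branch $\gamma_F$ of $F$, with $\gamma_Fz\in B(\gamma z,\delta_0/4)$. By (9.1),
$$e^{\Psi_n(F)-\Psi_n(F_0)}=\int e^{hv(F)}\,dp_n,\qquad v(F)=\log\frac{D(g\circ\gamma_F)(z)}{D(g\circ\gamma)(z)}. \tag{9.2}$$
By Lemma 2.2(c), the functions $v$ are uniformly Lipschitz in $F$. So the $\Psi_n$ are equicontinuous near $F_0$. Each $F_\zeta$ lies in the support of the law of $f_1\circ f_0$. Hence $\Psi_n(F_\zeta)-\Psi_n(F_0)\to0$ uniformly on a small ball $|\zeta|\le\epsilon$.

**Step 3: subharmonicity.** Write $\gamma_\zeta=\gamma_{F_\zeta}$, and let $\langle\cdot\rangle$ denote the average over this ball.

By (7.5), the sets $g(B(\gamma z,\delta_0/2))$ shrink uniformly to points. Rotate them to the origin. Up to a uniform error $o(1)$, $v(F_\zeta)$ is then the logarithm of the modulus of a non-vanishing holomorphic function of $\zeta$ equal to 1 at $\zeta=0$. So $\langle v\rangle=o(1)$ uniformly. Since $v$ is bounded, $e^{hv}\ge1+hv+v^2/C$. Averaging (9.2) gives
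$$\int\langle v^2\rangle\,dp_n\to0.$$

Choose $z_*$ in the support of $\mathcal M|_{J_2}$, a branch $\gamma$ at $z_*$, and put $y=\gamma z_*$. Take a disc $B$ around $z_*$ so small that every $\gamma_\zeta B$ lies in $B(y,\delta_0/2)$. By (7.3) and (9.1), $e^{\Psi_n(F_0)}\le CS_{-n,0}(y)$. So on the triples with this $\gamma$ and with $z\in B$, the measure $p_n$ dominates a fixed multiple of the product of $\mathcal M|_{B\cap J_2}$ and the probability vector $\big(Dg(y)^h/S_{-n,0}(y)\big)_g$.

Hence there are branches $g_n$ for which $\int_{B\cap J_2}\langle v^2\rangle\,d\mathcal M\to0$. Let $G$ be a limit of their normalizations on $B(y,\delta_0)$. By (2.4), in local coordinates,
$$|(G\circ\gamma_\zeta)'(z)|=|(G\circ\gamma_0)'(z)|$$
for all small $\zeta$ and all $z\in B$ in the support of $\mathcal M|_{J_2}$. That support has no isolated points, because $h>0$. A holomorphic function of $\zeta$ with constant modulus is constant. By the identity theorem,
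$$G\circ\gamma_\zeta=G\circ\gamma_0+b(\zeta)\quad\text{on }B \tag{9.3}$$
for some holomorphic function $b$.

**Step 4: contradiction.** Differentiating $F_\zeta\circ\gamma_\zeta=\mathrm{id}$ gives
$$\partial_c\gamma_\zeta=-\mathbf v\circ\gamma_\zeta\ \text{ at }\zeta=0,\qquad\partial_{c'}\gamma_\zeta=-(\varphi_c^*\mathbf v)\circ\gamma_\zeta\ \text{ at }\zeta=(c,0).$$
By (9.3), $dG(\mathbf v)$ and $dG(\varphi_c^*\mathbf v)$ are non-zero constants. Let $\alpha$ be the rational 1-form with $\alpha(\mathbf v)=1$. Then $\varphi_c^*\alpha$ is a non-zero constant multiple of $\alpha$ for all small $c$. Comparing orders,
$$\operatorname{ord}_z\alpha+1=\deg_z\varphi_c\cdot\big(\operatorname{ord}_{\varphi_c(z)}\alpha+1\big).$$

So every $\varphi_c$ with $c$ small maps the finite non-empty set of poles of $\alpha$ into itself. Thus $\varphi_c(z)$ is constant in $c$ at each pole $z$. Since $\tau$ is noisy, we must be in the polynomial case, with $\infty$ the only pole. Then $\operatorname{ord}_\infty\alpha\le-2$, whereas the formula at $z=\infty$ forces $\operatorname{ord}_\infty\alpha=-1$.

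This contradiction excludes $0<\mathcal M(J)<\infty$. Together with Step 1, it proves Theorem C(c). ∎

Corollary D follows, because the uniform law on $D(c,r)$ is noisy and is locally Lipschitz in $(c,r)$ for the total variation distance.
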